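\documentclass{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newcommand{\eps}{\varepsilon}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\dist}{dist}

\title{Near-Optimal Distance Preservers for Many Pairs,\\ and Sparser Additive Spanners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bodwin and Vassilevska Williams proved that any $p\ge n$ demand pairs in an $n$-node undirected unweighted graph have a \emph{distance preserver} on $O(n^{2/3}p^{2/3})$ edges.
We improve this polynomially for every $p=n^{\alpha}$ with $1<\alpha<2$, to
\[ p^{2/3}\, n^{\frac23\sqrt{1-(\alpha-1)(2-\alpha)}+o(1)}. \]
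For $p=n^{2-\theta}$ and small $\theta$, the earlier bound spends $n^{\theta/3}$ edges per pair, ours spends about $n^{\theta^2/4}$, and a construction of Coppersmith and Elkin requires about $n^{\theta^2/8}$.
So the optimal number of edges per pair is $n^{\Theta(\theta^2)}$.

We then use these preservers to build \emph{additive spanners} that are polynomially sparser than those previously known, for every error $n^b$ with $0<b\le 1/5$.
For example, error $n^{1/8+\eps}$ can be achieved with $O(n^{1.179})$ edges.
\end{abstract}

\section{Introduction}

How many edges of a graph must be kept if its shortest path distances are to survive?
The question has two standard forms.
One may ask to keep selected distances exactly, or to keep all distances approximately.
Bodwin and Vassilevska Williams \cite{BV21} proved upper bounds for both problems, and showed how progress on the first leads to progress on the second.
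We strengthen both of their bounds.
Throughout, graphs are undirected and unweighted.

\subsection{Distance Preservers}

\begin{definition}[Distance Preservers \cite{CE06}]
Let $G$ be a graph and $P$ a set of node pairs, called demand pairs.
A subgraph $H$ is a \emph{distance preserver} if $\dist_H(s,t)=\dist_G(s,t)$ for every $(s,t)\in P$.
It is \emph{minimal} if no proper subset of its edges has this property.
\end{definition}

For $n$ nodes and $p$ pairs, Coppersmith and Elkin \cite{CE06} gave the upper bound $O(\min\{n+n^{1/2}p,\,np^{1/2}\})$.
They also proved, for every integer $d\ge 2$, the lower bound
\begin{equation}\label{eq:ce}
\Omega\left(n^{\frac{2d}{d^2+1}}\,p^{\frac{d^2-d}{d^2+1}}\right).
\end{equation}
The upper bound was improved in \cite{BV21} to $O(n^{2/3}p^{2/3}+np^{1/3})$, with the conjecture that the second term can be replaced by $n$.
After progress by Chen, Chen, Tan, and Yang \cite{CCTY26}, Green-Maimon and Parter \cite{GP26} recently proved the conjecture up to a factor of $(\log n)^{2/3}$.
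These advances concern $p\le n$.
For larger $p$, the only improvement on $n^{2/3}p^{2/3}$ that we know of is Bodwin's bound through the Ruzsa--Szemer\'edi function \cite{Bod21}, which helps when $p=n^{2-o(1)}$.
We obtain a polynomial improvement everywhere in between.

\begin{theorem}\label{thm:main}
If a minimal distance preserver for $p$ pairs in an $n$-node graph has $e\ge\max\{n,p\}$ edges, then
\begin{equation}\label{eq:main}
\log\frac{n^2}{e}\ \ge\ 2\sqrt{\log\frac en\cdot\log\frac ep}\ -\ o(\log n).
\end{equation}
In particular, any $p=n^\alpha$ pairs with $1\le\alpha\le2$ have a distance preserver on
\[ p^{2/3}\, n^{\frac23\sqrt{1-(\alpha-1)(2-\alpha)}+o(1)} \]
edges.
\end{theorem}

The following table compares the exponents of $n$.
\begin{center}
\begin{tabular}{l|cccc}
demand pairs & $n^{1.25}$ & $n^{1.5}$ & $n^{1.75}$ & $n^{1.9}$\\ \hline
upper bound of \cite{BV21} & 1.500 & 1.667 & 1.834 & 1.934\\
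Theorem \ref{thm:main} & 1.435 & 1.578 & 1.768 & 1.903\\
lower bound (\ref{eq:ce}) & 1.352 & 1.540 & 1.758 & 1.901
\end{tabular}
\end{center}

Write $p=n^{2-\theta}$.
Theorem \ref{thm:main} gives $p\cdot n^{\theta^2/4+O(\theta^3)+o(1)}$ edges, and (\ref{eq:ce}) with $d=\lceil4/\theta\rceil$ gives $p\cdot n^{\theta^2/8-O(\theta^3)}$.
The earlier upper bound is $p\cdot n^{\theta/3}$.
Thus the Behrend-like shape of the lower bound is correct, and the remaining gap in the exponent tends to a factor of two.
We have not been able to close this gap, and Theorem \ref{thm:main} gives nothing new for $p\le n$.
We expect that the lower bound has the right constant.

\begin{conjecture}
Any $p=n^{2-\theta}$ demand pairs have a distance preserver on $p\cdot n^{\theta^2/8+O(\theta^3)+o(1)}$ edges.
\end{conjecture}

\paragraph{Technical Overview of the Preserver Bound.}
Path segments that all head toward one target node form a \emph{bridge-free} path system, in the terminology of Bodwin, Hoppenworth, and Trabelsi \cite{BHT23}.
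An observation from \cite{BV21} supplies each segment with many targets.
We then bootstrap.
If segments have many targets, then a typical target has a bridge-free system of high degree.
Such a system reaches many nodes, and each node that it reaches is a new target.
The number of targets keeps growing unless (\ref{eq:main}) holds.

This requires a new lower bound on the number of nodes in a bridge-free system, which we prove by a similar bootstrap inside an extremal counterexample.
There we study \emph{intervals}, the sets of nodes lying between two given nodes.
An interval slightly longer than a path is small, yet extremality forces it to contain larger and larger subintervals.
These intervals play a role like that of the caps and Macbeath regions of convex geometry \cite{BL88}.
The strategy is also in the spirit of the density increment of Pham and Zakharov for non-averaging sets \cite{PZ24}, although we have no ambient group or convex body.

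\subsection{Additive Spanners}

\begin{definition}[Additive Spanners]
A subgraph $H$ of $G$ is a \emph{$+\beta$ spanner} if $\dist_H(s,t)\le\dist_G(s,t)+\beta$ for all nodes $s,t$.
\end{definition}

Every graph has a $+6$ spanner on $O(n^{4/3})$ edges \cite{BKMP10}, and any polynomial saving in size forces polynomial error \cite{AB17}.
For error $\beta=n^b$ with $b\le1/5$, the best published size bound that we know of is about $n^{4/3-7b/9}$ \cite{BV21}, which improved on \cite{Che13}.
Tan and Zhang \cite{TZ23} improved the other end of the tradeoff, obtaining error $O(n^{0.403})$ with linear size.
We prove:

\begin{theorem}\label{thm:span}
For all $0<b\le1/5$ and $\eps>0$, every $n$-node graph has a $+O(n^{b+\eps})$ spanner on $O(n^{1+\delta(b)+\eps})$ edges, where
\[ \delta(b)=\frac{1-11b+2\sqrt{1-4b+31b^2}}{9}. \]
\end{theorem}

The size exponent $1+\delta(b)$ is at most $4/3-b$ throughout this range, and it equals $4/3-5b/3+O(b^2)$ for small $b$.
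The theorem does not address linear-size spanners.
The construction follows the cluster framework of \cite{BV21}, with the path buying of \cite{BKMP10} and with prefix and suffix sampling as in \cite{Che13,TZ23}.
Its new ingredient is Theorem \ref{thm:main}.

\section{Distance Preservers}

In this section all objects depend on a parameter $n$, which tends to infinity along some sequence.
We write $A\lesssim B$ for $A\le n^{o(1)}B$, and $A\approx B$ when also $B\lesssim A$.
When such a bound is asserted for many nodes or paths at once, the $o(1)$ is the same for all of them.

\subsection{Path Systems}

A \emph{path system} is a finite set of nodes with a family of \emph{paths}, which are nonempty sequences of distinct nodes.
An \emph{incidence} is a path together with a node on it.
The \emph{average length} is the number of incidences per path, and the \emph{average degree} is the number of incidences per node.
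A \emph{subsystem} is formed by keeping some of the nodes and replacing each path by any number of disjoint subsequences on those nodes.

We write $u\preceq v$, and say that $u$ \emph{reaches} $v$, if one can get from $u$ to $v$ by zero or more forward moves along paths.
The \emph{interval} $[u,v]$ is the set of nodes $z$ with $u\preceq z\preceq v$.

\begin{definition}[Bridge-Free Systems, cf.\ \cite{BHT23}]
A path system is \emph{bridge-free} if $\preceq$ is a partial order and, whenever $u$ precedes $v$ on a path, no other path contains $u$ followed later by a node $z\preceq v$.
\end{definition}

Subsystems of a bridge-free system are bridge-free, and two of its paths share at most one node.
Moreover, if $u$ precedes $v$ on a path $\pi$, then $[u,v]$ is exactly the part of $\pi$ from $u$ to $v$, since a walk from $u$ to $v$ can never step off $\pi$.

\begin{definition}[Rich Nodes]
Fix a path system and parameters $\ell,\Delta>0$.
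Every node is \emph{$0$-rich}.
A node $z$ is \emph{$j$-rich} if at least $\Delta$ paths contain $z$ and, after $z$, at least $\ell$ nodes that are $(j-1)$-rich.
We call these paths the \emph{witnesses} for $z$.
\end{definition}

By induction, every $j$-rich node is $(j-1)$-rich.

\begin{lemma}\label{lem:manyrich}
Let $\ell\ge1$.
If a system has average length at least $8J\ell$ and average degree at least $4J\Delta$, then at least half of its incidences are at $J$-rich nodes.
\end{lemma}
\begin{proof}
Perform $J$ rounds of pruning.
In each round, first delete the last $\lceil\ell\rceil$ remaining incidences of every path.
Then delete all incidences at nodes that have fewer than $\Delta$ left.
By induction, a node that keeps an incidence after round $j$ is $j$-rich.
In total we delete at most $2J\ell$ incidences per path and $J\Delta$ per node, which is at most half of all incidences.
\end{proof}

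\begin{lemma}\label{lem:richdense}
Let $z$ be $J$-rich in a system with at most $N$ nodes.
Then there is a subsystem of average length at least $\ell$ and average degree at least $\Delta N^{-1/J}$, all of whose nodes are reached by $z$.
\end{lemma}
\begin{proof}
Let $A_j$ be the set of $j$-rich nodes reached by $z$.
Since $z\in A_J\subseteq\dots\subseteq A_0$, some $j\ge 1$ has $|A_{j-1}|\le N^{1/J}|A_j|$.
Restrict every path to $A_{j-1}$, and discard the paths left with fewer than $\ell$ nodes.
All witnesses for the nodes of $A_j$ survive, so at least $\Delta|A_j|$ incidences remain.
\end{proof}

Call a triple $(\kappa,\delta,m)$ of positive reals \emph{feasible} if, along some sequence $n\to\infty$, there are bridge-free systems with $\lesssim n^m$ nodes, average length $\gtrsim n^\kappa$, and average degree $\gtrsim n^\delta$.
By a diagonal argument, a limit of feasible triples is feasible if its coordinates are positive.
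The next bound is a known one \cite{AB18,BHT23}.

\begin{lemma}\label{lem:base}
Every feasible triple satisfies $m\ge\delta+2\kappa$.
\end{lemma}
\begin{proof}
By Lemma \ref{lem:manyrich}, there is a $2$-rich node for some $\ell\approx n^\kappa$ and $\Delta\approx n^\delta$.
So some path $\pi$ has at least $\ell$ nodes that are $1$-rich.
For each such node $z$ and each of its witnesses other than $\pi$, list the nodes after $z$ on that witness.
The list has at least $\ell^2(\Delta-1)$ entries.

No node $v$ is listed twice.
Two paths through the same $z$ cannot both contain $v$.
And if $v$ were listed for both $z$ and a later node $z'$ of $\pi$, then $\pi$ would lead from $z$ to $z'\preceq v$, which bridge-freeness forbids.
\end{proof}

Finally, we need to cut all paths into short pieces in a coordinated way.

\begin{lemma}[Slabs]\label{lem:slabs}
Consider a bridge-free system on $N\ge 2$ nodes, all of whose paths have more than $h\ge1$ nodes.
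The nodes can be partitioned into \emph{slabs}, each meeting every path in a contiguous piece, so that an $\Omega(1/\log N)$ fraction of the incidences lie in pieces with between $\Omega(h/\log N)$ and $h$ nodes.
\end{lemma}
\begin{proof}
Number the nodes by a linear extension of $\preceq$, and consider the $L=O(\log N)$ levels of dyadic ranges of numbers.
A path $\pi$ is partitioned by the maximal dyadic ranges that hold at most $h$ of its nodes.
The parent of such a range holds more than $h$ nodes of $\pi$, and each level has at most $|\pi|/h$ such parents.
So there are at most $2L|\pi|/h$ parts, and those with fewer than $h/(4L)$ nodes cover at most half of $\pi$.
Take as slabs the ranges of the level that accounts for the most incidences in the other parts.
\end{proof}

\subsection{The Size of Bridge-Free Systems}

\begin{theorem}\label{thm:bridge}
Every feasible triple satisfies $m\ge\delta+2\kappa+2\sqrt{\kappa\delta}$.
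\end{theorem}

We assume for the rest of this subsection that the theorem is false.

\paragraph{An Extremal Counterexample.}
For some $0<\gamma<1$, the function
\[ \Phi(\kappa,\delta,m)=m-\delta-2\kappa-2\gamma\sqrt{\kappa\delta} \]
takes a negative value $\Phi_0$ at a feasible triple, whose third coordinate we call $m_0$.
By Lemma \ref{lem:base}, the feasible triples with $m\le m_0$ and $\Phi\le\Phi_0$ satisfy $\kappa,\delta\le m$ and $\kappa\delta\ge\Phi_0^2/4$.
Hence they form a compact set.
Fix a minimizer $(\kappa,\delta,m)$ of $\Phi$ on this set, and put
\[ k=n^\kappa,\qquad D=n^\delta,\qquad M=n^m. \]

The two partial derivatives of $2\gamma\sqrt{\kappa\delta}$ have product $\gamma^2<1$.
Choose slightly larger constants $\mu,\lambda$ with $\mu\lambda<1$.
Then choose $0<\eta<\min\{\kappa,\delta\}$ so that
\[ 2\gamma\sqrt{\kappa\delta}-2\gamma\sqrt{(\kappa-x)(\delta-y)}\le\mu x+\lambda y \qquad\text{for all } 0\le x,y\le\eta. \]

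We next make the systems realizing this triple regular.
Discard the paths of less than half the average length.
Now no degree exceeds the number of nodes.
Keep only the nodes whose degree lies in the dyadic range that carries the most incidences.
We have lost a factor of $O(\log n)$ in the number of incidences, so the systems still realize $(\kappa,\delta,m)$.
By minimality of $\Phi$, all degrees are now $\approx D$ and there are $\approx M$ nodes.
Finally, cut long paths into blocks of at most $k$ nodes.
We obtain a system $\cS$ with
\begin{itemize}
\item $\approx M$ nodes, each of degree $\lesssim D$;
\item $\lesssim MD/k$ paths, each with at most $k$ nodes;
\item $\gtrsim MD$ incidences.
\end{itemize}
From now on, $\preceq$ and intervals refer to $\cS$.

\begin{lemma}[Reach]\label{lem:reach}
Let $0\le x,y\le\eta$ and $J\to\infty$.
Suppose $z$ is $J$-rich in a subsystem $\cF$ of $\cS$, with parameters $\ell\gtrsim kn^{-x}$ and $\Delta\gtrsim Dn^{-y}$.
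Then $z$ reaches $\gtrsim Mn^{-(2+\mu)x-(1+\lambda)y}$ nodes within $\cF$.
\end{lemma}
\begin{proof}
Otherwise, Lemma \ref{lem:richdense} shows that $(\kappa-x,\delta-y,m')$ is feasible for some $m'<m-(2+\mu)x-(1+\lambda)y$.
This triple has a smaller value of $\Phi$.
\end{proof}

\paragraph{Anchors.}
Let $\tau=\eta/(2+\mu)$, and call an interval \emph{thin} if it has at most $2Mn^{-\tau}$ nodes.
Let $\pi$ be a subsequence of a path, with first node $s$ and last node $t$.
An \emph{anchor} for $\pi$ is a node $w\succeq t$ such that $[s,w]$ is thin.

Let $\mathsf A(\nu)$ be the following statement.
\begin{quote}
There are $\gtrsim MD/k$ subsequences, taken from different paths of $\cS$, each of which has $\gtrsim k$ nodes and $\gtrsim Mn^{-\nu}$ anchors.
\end{quote}
We will repeatedly use a simple averaging fact.
Given any $\gtrsim MD$ incidences of $\cS$, there are $\gtrsim MD/k$ paths that each contain $\gtrsim k$ of them.

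\begin{lemma}[Initial Anchors]\label{lem:start}
$\mathsf A(\eta)$ holds.
\end{lemma}
\begin{proof}
Let $\phi(z)$ be the number of nodes that reach $z$.
Group the nodes by the value of $\lfloor\phi(z)/(Mn^{-\tau})\rfloor$.
There are $\lesssim n^\tau$ groups.
Let $\cF$ be obtained by cutting every path into its intersections with the groups.
Then $\cF$ has average length $\gtrsim kn^{-\tau}$ and average degree $\gtrsim D$.

Take $J=\lceil\log n\rceil$.
By Lemma \ref{lem:manyrich}, half of the incidences are at nodes that are $J$-rich in $\cF$, for some $\ell\approx kn^{-\tau}$ and $\Delta\approx D$.
So $\gtrsim MD/k$ paths of $\cS$ have a prefix $\pi$ of $\gtrsim k$ nodes that ends at a $J$-rich node $z$.
By Lemma \ref{lem:reach}, $z$ reaches $\gtrsim Mn^{-(2+\mu)\tau}=Mn^{-\eta}$ nodes $w$ of its own group.

Each such $w$ is an anchor for $\pi$.
Indeed, let $s$ be the first node of $\pi$.
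A node of $[s,w]$ that reaches $z$ belongs to $[s,z]=\pi$, and $|\pi|\le k\le Mn^{-\tau}$ by Lemma \ref{lem:base}.
The other nodes of $[s,w]$ number at most $\phi(w)-\phi(z)\le Mn^{-\tau}$.
\end{proof}

The main step multiplies the number of anchors.
Set
\[ \rho=\frac{(1+\mu)(1+\lambda)}{2+\mu+\lambda}. \]
Since $\mu\lambda<1$, we have $\rho<1$.

\begin{lemma}[More Anchors]\label{lem:step}
If $0<\nu\le\eta$ and $\mathsf A(\nu)$ holds, then $\mathsf A(\rho\nu)$ holds and $\rho\nu\ge\tau$.
\end{lemma}
\begin{proof}
Let $\cT$ be the subsystem given by $\mathsf A(\nu)$.
For each path $\pi$ of $\cT$, fix a set $W(\pi)$ of exactly $K$ anchors, where $K\approx Mn^{-\nu}$.
Define $x=(1+\lambda)\nu/(2+\mu+\lambda)$, so that $0<x<\nu$ and
\begin{equation}\label{eq:balance}
(1+\mu)x=(1+\lambda)(\nu-x)=\rho\nu .
\end{equation}

\emph{Step 1: slabs.}
Apply Lemma \ref{lem:slabs} to $\cT$ with $h=kn^{-x}$.
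Let $\cF$ consist of the pieces that it provides.
Each has $\approx h$ nodes and at most $h$ nodes, and together they have $\gtrsim MD$ incidences.

Fix a large enough $Q=n^{o(1)}$, which in particular makes all degrees at most $QD$.
Then let $J$ tend to infinity so slowly that $(4Q^3J^2)^J=n^{o(1)}$.
Put $\ell=h/(QJ)$ and $\Delta=D/(QJ)$, and let $R_j$ be the set of $j$-rich nodes of $\cF$.
By Lemma \ref{lem:manyrich}, half of the incidences of $\cF$ are at nodes of $R_J$.

For a path $\pi$ of $\cT$, consider the nodes of $R_J$ that lie on its pieces in $\cF$.
Retain the $\gtrsim MD/k$ paths that have $\gtrsim k$ such nodes.
For each retained path, let $\pi^-$ be the first half of these nodes and $\pi^+$ the second half.

\emph{Step 2: few nodes are shallow.}
Fix a node $w$, and let $U=\{u: u\preceq w\}$.
Let $\cF'$ be the system on $U$ formed by the pieces of $\cF$ that lie entirely in $U$.
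Let $R'_j$ be its set of $j$-rich nodes for the parameters $\ell/2$ and $\Delta/2$.
Define
\[ X_j=(R_j\cap U)\setminus R'_j, \]
so that $X_0$ is empty.

Let $z\in X_j$.
More than $\Delta/2$ of the witnesses for $z$ in $\cF$ fail to be witnesses in $\cF'$.
A failing piece either meets $U$ without lying in it, or has more than $\ell/2$ nodes in $X_{j-1}$.
The set $U$ meets each path in a prefix, so each path of $\cT$ has at most one piece of the first kind.
There are at most $2QD|X_{j-1}|/\ell$ pieces of the second kind.
As each piece has at most $h$ nodes,
\[ |X_j|\le\frac{2h}{\Delta}\,|\cT|+4Q^3J^2\,|X_{j-1}|, \]
where $|\cT|\lesssim MD/k$ is the number of paths.
Writing $X(w)$ for $X_J$, we conclude that
\begin{equation}\label{eq:shallow}
|X(w)|\lesssim Mh/k=Mn^{-x}.
\end{equation}

On the other hand, Lemma \ref{lem:reach} applies to the nodes of $R'_J$ in $\cF'$, and moves in $\cF'$ never leave a slab.
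Therefore
\begin{equation}\label{eq:deep}
z\in R_J,\ \ z\preceq w,\ \ z\notin X(w)\quad\Longrightarrow\quad [z,w]\text{ has }\gtrsim Mn^{-(2+\mu)x}\text{ nodes in the slab of }z.
\end{equation}

\emph{Step 3: a large interval.}
We claim that $\gtrsim MD/k$ retained paths $\pi$ have a node $z\in\pi^+$ and an anchor $w\in W(\pi)$ with
\begin{equation}\label{eq:goal}
|[z,w]|\gtrsim Mn^{-\rho\nu}.
\end{equation}
Call a retained path \emph{deep} if, for some $w\in W(\pi)$, at least half of $\pi^+$ lies outside $X(w)$.

Suppose first that at least half of the retained paths are deep.
For such a path, the nodes of $\pi^+\setminus X(w)$ lie in $\gtrsim k/h=n^x$ different slabs.
Let $z$ be the first node of $\pi^+$.
Summing (\ref{eq:deep}) over these slabs gives $|[z,w]|\gtrsim Mn^{-(1+\mu)x}$, which is (\ref{eq:goal}) by (\ref{eq:balance}).

Suppose instead that at least half are not deep.
For each node $w$, form a system $\cF_w$ on the node set $X(w)$.
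Its paths are the sequences $\pi^+\cap X(w)$, for all retained paths $\pi$ that are not deep and have $w\in W(\pi)$.
Each of these has $\gtrsim k$ nodes.
The disjoint union of all the $\cF_w$ has $\gtrsim MDK$ incidences, and by (\ref{eq:shallow}) it has $\lesssim M^2n^{-x}$ nodes.
So its average degree is $\gtrsim Dn^{-(\nu-x)}$.

By Lemma \ref{lem:manyrich}, half of the incidences of this union are at $J$-rich nodes, now with parameters $\approx k$ and $\approx Dn^{-(\nu-x)}$.
One path $\pi$ accounts for at most $kK$ incidences.
Hence $\gtrsim MD/k$ paths $\pi$ have an anchor $w\in W(\pi)$ and a node $z\in\pi^+$ that is $J$-rich in $\cF_w$.
All nodes of $\cF_w$ reach $w$, so Lemma \ref{lem:reach} gives $|[z,w]|\gtrsim Mn^{-(1+\lambda)(\nu-x)}$.
This is again (\ref{eq:goal}).

\emph{Step 4: conclusion.}
Take $\pi,z,w$ as in (\ref{eq:goal}), and let $s$ be the first node of $\pi$.
Every $u\in[z,w]$ is reached by all of $\pi^-$, and $[s,u]$ lies inside the thin interval $[s,w]$.
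So $u$ is an anchor for $\pi^-$, which proves $\mathsf A(\rho\nu)$.
The interval $[z,w]$ is itself thin, so (\ref{eq:goal}) also forces $\rho\nu\ge\tau$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bridge}]
Lemmas \ref{lem:start} and \ref{lem:step} give $\rho^i\eta\ge\tau$ for every fixed $i\ge1$.
This is impossible, because $\rho<1$ and $\tau>0$.
\end{proof}

\subsection{From Bridge-Free Systems to Preservers}

Let $H$ be a minimal preserver with $n$ nodes, $p$ demand pairs, and $e$ edges.
All distances in this subsection are in $H$.
Put $k=e/p$ and $D=e/n$.

By minimality, each edge lies on every shortest path of some demand pair.
As in \cite{BV21,GP26}, we assign the edge to one such pair.
For each pair $(s,t)$, fix a shortest path and orient it from $s$ to $t$.
List in order the tails of the edges assigned to the pair.
The nonempty lists form a path system $\cS_H$ with $e$ incidences.
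Different incidences at a node $u$ correspond to different edges at $u$.
Furthermore:
\begin{quote}
$(*)$ If $u$ precedes $v$ on a path $\pi$ of $\cS_H$, then every shortest $u$--$v$ path in $H$ begins with the edge that corresponds to the incidence $(\pi,u)$.
\end{quote}
Indeed, a shortest $u$--$v$ path can be spliced into the shortest path of the demand pair.
The result must still use the assigned edge, and it must do so on leaving $u$.

\begin{definition}[Targets]
A node $w$ is a \emph{target} for a subsequence $\pi$ of a path of $\cS_H$ if $\dist(u,w)=\dist(u,v)+\dist(v,w)<\infty$ whenever $u$ precedes $v$ on $\pi$.
\end{definition}

\begin{lemma}\label{lem:target}
Let $\cF$ be a subsystem of $\cS_H$ whose paths have a common target $w$.
Then $\cF$ is bridge-free.
Moreover, if $u$ lies on a path of $\cF$ and reaches $v$ in $\cF$, then $\dist(u,w)=\dist(u,v)+\dist(v,w)$.
\end{lemma}
\begin{proof}
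A walk from $u$ to $v$ in $\cF$ expands to a walk in $H$ of length $\dist(u,w)-\dist(v,w)$.
By the triangle inequality, this is a shortest path.
That gives the last assertion, and it shows that $\cF$ has no cycle.
A violation of bridge-freeness would expand to a shortest $u$--$v$ path that leaves $u$ by the wrong edge, contrary to $(*)$.
\end{proof}

Suppose that (\ref{eq:main}) fails.
Passing to a subsequence, we have $k\approx n^\kappa$ and $D\approx n^\delta$ with $\kappa,\delta>0$, and
\[ f:=1-\delta<2\sqrt{\kappa\delta}. \]
Let $\mathsf T(\sigma)$ be the following statement.
\begin{quote}
Some subsystem of $\cS_H$ has $\gtrsim p$ paths, each of which has $\approx k$ nodes and $\gtrsim n^\sigma$ targets.
\end{quote}
The next lemma adapts the pigeonhole argument for nearby sources in \cite{BV21}.

\begin{lemma}[Initial Targets]\label{lem:tstart}
$\mathsf T(\kappa+\delta)$ holds.
\end{lemma}
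\begin{proof}
Delete the nodes that lie on fewer than $D/2$ paths of $\cS_H$.
Cut what remains of the paths into blocks of $4\lfloor k/16\rfloor$ nodes, discarding leftovers.
At least $e/4$ incidences survive, so there are at least $p$ blocks.

Divide a block into four quarters.
Each node of the last quarter has at least $D/2$ neighbors in $H$, and no node has more than three neighbors on a shortest path.
So the last quarter has $\Omega(kD)$ distinct neighbors.
Let $w$ be one of them, adjacent to the node $z$ of the last quarter.

As $u$ moves through the first three quarters, the quantity $\dist(u,w)-\dist(u,z)$ never decreases, by the triangle inequality.
It takes values in $\{-1,0,1\}$, so it is constant on one of these quarters.
Then $w$ is a target for that quarter.
Hence some quarter of the block has $\Omega(kD)$ targets.
\end{proof}

\begin{lemma}[More Targets]\label{lem:tstep}
If $\sigma>f$ and $\mathsf T(\sigma)$ holds, then $\mathsf T\big(\sigma-f+2\kappa+2\sqrt{\kappa(\sigma-f)}\big)$ holds.
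\end{lemma}
\begin{proof}
Choose exactly $K\approx n^\sigma$ targets for each path $\pi$ given by $\mathsf T(\sigma)$, and split $\pi$ into halves $\pi^-,\pi^+$.
For each node $w$, let $\cF_w$ consist of the halves $\pi^+$ for which $w$ was chosen.
The disjoint union of these systems has $\gtrsim eK$ incidences on at most $n^2$ nodes.
So its average degree is $\gtrsim n^{\sigma-f}$.

Apply Lemma \ref{lem:manyrich} to the union, with $J=\lceil\log n\rceil$, $\ell\approx k$, and $\Delta\approx n^{\sigma-f}$.
Each $\pi$ accounts for $\lesssim kK$ incidences.
Hence $\gtrsim p$ paths $\pi$ have a chosen target $w$ and a node $z\in\pi^+$ that is $J$-rich in $\cF_w$.
This system is bridge-free by Lemma \ref{lem:target}.
By Lemma \ref{lem:richdense} and Theorem \ref{thm:bridge}, $z$ reaches
\[ \gtrsim n^{\sigma-f+2\kappa+2\sqrt{\kappa(\sigma-f)}} \]
nodes $v$ in $\cF_w$.

For any such $v$ and any $u\in\pi^-$, Lemma \ref{lem:target} gives
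\[ \dist(u,w)=\dist(u,z)+\dist(z,v)+\dist(v,w). \]
Thus $\dist(u,v)=\dist(u,z)+\dist(z,v)$ for all $u\in\pi^-$, and so $v$ is a target for $\pi^-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\sigma_0=\kappa+\delta$.
We have $\sigma_0\ge2\sqrt{\kappa\delta}>f$.
The assumption $f^2<4\kappa\delta$ rearranges to $(f-2\kappa)^2<4\kappa(\sigma_0-f)$, and therefore
\[ g:=2\kappa+2\sqrt{\kappa(\sigma_0-f)}-f>0. \]
By Lemma \ref{lem:tstep}, $\mathsf T(\sigma)$ implies $\mathsf T(\sigma+g)$ for every $\sigma\ge\sigma_0$.
Starting from Lemma \ref{lem:tstart}, a bounded number of steps yields a path with more than $n$ targets.
This contradiction proves (\ref{eq:main}).

Now let $p=n^\alpha$ and $e=n^\xi$.
If $\xi\ge\alpha$, then (\ref{eq:main}) reads $(2-\xi)^2\ge4(\xi-1)(\xi-\alpha)-o(1)$.
Solving the quadratic gives
\[ \xi\le\tfrac23\Big(\alpha+\sqrt{1-(\alpha-1)(2-\alpha)}\Big)+o(1). \]
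The right side is at least $\alpha$, so the bound also holds when $\xi<\alpha$.
\end{proof}

\section{Additive Spanners}

We now prove Theorem \ref{thm:span}.
Fix $0<b\le1/5$ and a small $\eps>0$, and let $n$ be large.
We allow losses of $n^{O(\eps)}$, which are removed at the end by rescaling $\eps$.
We ignore the rounding of parameters.
Write $\delta=\delta(b)$, and set
\[ \beta=n^b,\qquad D=n^{\delta+\eps},\qquad m_0=(n\beta)^{1/3},\qquad q_0=\frac{m_0^2}{\beta^2}=\frac{n}{\beta m_0}. \]
Let $f_0=(1+b)/3-\delta$ and $\kappa_0=2b-f_0$.
The number $\delta$ is the positive root of $(1+b+3\delta)^2=36\delta(\delta+2b)$.
This equation says that $\kappa_0\ge0$ and
\begin{equation}\label{eq:root}
f_0=2\sqrt{\kappa_0\delta}.
\end{equation}
The condition $b\le1/5$ is equivalent to $9\delta\ge1+b$, and so $m_0\le D^3$.

\begin{lemma}[Capacity]\label{lem:cap}
In a graph with $m\le n$ nodes, any $p\le\min\{m,m_0\}^2/\beta^2$ pairs have a distance preserver on at most $mD$ edges.
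\end{lemma}
\begin{proof}
Suppose that a smallest preserver has $e>mD$ edges, so that $m>D$.
Write $m=m_0n^s$.
Then
\[ \log_n\frac{m^2}{e}\le f_0+s-\eps,\qquad \log_n\frac em\ge\delta,\qquad \log_n\frac ep\ge\kappa_0+|s|. \]
Theorem \ref{thm:main} gives $f_0+s-\eps\ge2\sqrt{(\kappa_0+|s|)\delta}-o(1)$.
This contradicts (\ref{eq:root}) if $s\le0$.
It also does so if $s>0$ and $\kappa_0+s\le\delta$, because $2\sqrt{\kappa\delta}$ has slope at least $1$ in $\kappa$ for $\kappa\le\delta$.

In the remaining case, $s>0$ and $\kappa_0+s>\delta$.
The bound $e=O(m^{2/3}p^{2/3}+mp^{1/3})$ of \cite{BV21} can be rewritten as
\[ \frac{m^2}{e}=\Omega\left(\frac ep\cdot\min\Big\{\frac ep,\frac em\Big\}\right). \]
It gives $f_0+s-\eps\ge\kappa_0+s+\delta-o(1)$, whereas (\ref{eq:root}) gives $f_0\le\kappa_0+\delta$.
\end{proof}

\subsection{Clustering}

Let $B(v,r)$ be the set of nodes within distance $r$ of $v$.

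\begin{lemma}[\cite{BV21}]\label{lem:cluster}
There are nodes $v_i$ and integers $\beta\le r_i\le\beta n^{O(\eps)}$ such that the balls $B(v_i,r_i)$ cover the graph and $\sum_i|B(v_i,2r_i)|=O_\eps(n)$.
\end{lemma}

We call $C_i=B(v_i,2r_i)$ a \emph{cluster} and $B(v_i,r_i)$ its \emph{core}.
A cluster is \emph{small} if it has at most $m_0$ nodes, and \emph{large} otherwise.
Let $R=4\max_i r_i$, which bounds the distance between any two nodes of a cluster.

\subsection{Initialization Phase}

We use two known constructions.
Every graph has a subgraph on $O(n)$ edges that stretches distances by a factor of $O(\log n)$ \cite{ADDJS93}.
Also, every $m$-node graph has a $+6$ spanner on $O(m^{4/3})$ edges and, for each fixed $0<c<1/3$, a $+O(m^{1-3c})$ spanner on $O(m^{1+c})$ edges \cite{BKMP10}.
Rounding $c$ up to a multiple of $\eps$, we get error $O(1+m/D^3)$ with $O(mDn^\eps)$ edges for every $m\le n$.

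Let $H_0$ be the union of the following subgraphs.
\begin{enumerate}
\item A subgraph of $G$ with $O(n)$ edges and stretch $O(\log n)$.
\item For each small cluster $C_i$, choose $r_i<r_i^*\le2r_i$ so that at most $|C_i|/\beta$ nodes are at distance exactly $r_i^*$ from $v_i$.
Add a distance preserver in $G[C_i]$ for all pairs of these nodes.
\item For each large cluster $C_i$, add a spanner of $G[C_i]$ with error $O(1+|C_i|/D^3)$, which is $O(|C_i|/m_0)$.
\end{enumerate}
By Lemmas \ref{lem:cap} and \ref{lem:cluster}, $H_0$ has $n^{1+\delta+O(\eps)}$ edges.
We call an edge \emph{missing} if it is not in $H_0$.

Pairs at distance at most $2R+2$ already have error $O(R\log n)$.
For every other pair, fix a shortest path with as few missing edges as possible, and remove its first and last $R+1$ edges.
We call the result a \emph{route}.
The removed ends cost $O(R\log n)$ in $H_0$, so it suffices to approximate the distance between the two ends of each route.

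\begin{lemma}\label{lem:segments}
The missing edges of a route can be covered by edge-disjoint subpaths, called \emph{segments}, that are contained in and assigned to distinct large clusters.
Every segment except possibly the last has length at least $\beta$.
\end{lemma}
\begin{proof}
Suppose that a missing edge of the route has an endpoint in the core of a small cluster $C_i$.
In the untrimmed path, take the maximal subpath through this edge that stays in $B(v_i,r_i^*)$.
Its length is at most $R$, so it reaches neither end of the path.
Both of its ends are therefore at distance exactly $r_i^*$ from $v_i$.
We could replace it by an equally short path in the preserver of $C_i$, reducing the number of missing edges.
So there is no such edge.

Now repeatedly take the first uncovered missing edge, and let $u$ be its first endpoint.
Choose a cluster $C_i$ whose core contains $u$; this cluster is large.
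The next segment is the maximal subpath of the route that starts at $u$ and stays in $C_i$.
It has length at least $r_i$ unless the route ends first.
A shortest path between two nodes of the core stays in $C_i$, so the segment covers every later edge that starts in this core.
Thus $C_i$ is never chosen again.
\end{proof}

The \emph{weight} of a segment is the number of nodes in its cluster.
By item 3, a stretch of a route whose segments have total weight $O(\beta m_0)$ can be followed in $H_0$ with error $O(\beta)$.
So we need only consider routes of total weight at least $2\beta m_0$.

\subsection{Completion Phase}

The \emph{prefix} of a route is its shortest initial run of segments with total weight at least $\beta m_0$.
The \emph{suffix} is defined in the same way from the other end.

For any node $u$, the segments whose clusters contain $u$ lie within a subpath of length $2R$.
There are $O(R/\beta)=n^{O(\eps)}$ such segments.
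Hence the clusters of a prefix or suffix cover at least $\beta m_0n^{-O(\eps)}$ distinct nodes.
By random sampling, there is a set $S$ of $q_0n^{O(\eps)}$ nodes that meets a cluster of every prefix and of every suffix.

For each route, choose a prefix segment whose cluster contains some $a\in S$, and a suffix segment whose cluster contains some $a'\in S$.
The segments before the first choice have total weight less than $\beta m_0$, and so do those after the second.
Since the route has weight at least $2\beta m_0$, the first choice does not come after the second.
The subpath from the start of the first chosen segment to the end of the second is the \emph{middle} of the route.
Everything outside the middle costs error $O(\beta)$ in $H_0$.

We process the routes one at a time, maintaining \emph{marks} of the form $(a,C)$, where $a\in S$ and $C$ is a large cluster.
\begin{enumerate}
\item If the cluster $C$ of some segment in the middle already has both marks $(a,C)$ and $(a',C)$, skip the route.
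\item Otherwise, \emph{buy} the middle.
For each of its segments, record the two endpoints as a demand pair of the segment's cluster $C$, and create the marks $(a,C)$ and $(a',C)$.
\end{enumerate}
Finally, for each large cluster $C$, add a smallest distance preserver in $G[C]$ for its recorded pairs.
Together with $H_0$, these form the spanner $H$.

\begin{lemma}[Edge Bound]
$H$ has $n^{1+\delta+O(\eps)}$ edges.
\end{lemma}
\begin{proof}
Each pair recorded in a cluster $C$ creates a new mark on $C$.
So $C$ receives at most $|S|=q_0n^{O(\eps)}$ pairs.
Split them into $n^{O(\eps)}$ groups of at most $q_0$ pairs each.
By Lemma \ref{lem:cap}, they have a preserver on $|C|Dn^{O(\eps)}$ edges.
Now sum over the clusters using Lemma \ref{lem:cluster}.
\end{proof}

\begin{lemma}[Error Bound]
$H$ is a $+O(R\log n)$ spanner.
\end{lemma}
\begin{proof}
It remains to consider the two ends $x,x'$ of the middle of a route.
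If the middle was bought, then $H$ preserves exactly the distance between any two of its segment endpoints, including $x$ and $x'$.

Any two nodes of a cluster are at distance $O(R\log n)$ in $H$.
Consequently, a mark $(a,C)$ guarantees that
\[ \dist_H(a,u)\le\dist_G(a,u)+O(R\log n)\qquad\text{for all }u\in C. \]
Indeed, the purchase that created the mark has one segment endpoint in $C$, and one in a cluster containing $a$.

If the route was skipped, let $u$ be a node of its middle in a cluster $C$ that has both marks.
The node $x$ shares a cluster with $a$, and $x'$ shares a cluster with $a'$.
Travelling from $x$ to $x'$ through $a$, $u$, and $a'$ gives
\[ \dist_H(x,x')\le\dist_G(x,u)+\dist_G(u,x')+O(R\log n)=\dist_G(x,x')+O(R\log n).\qedhere \]
\end{proof}

Since $R=n^{b+O(\eps)}$, the last two lemmas prove Theorem \ref{thm:span}.

\end{document}
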